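\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathrm H}
\newcommand{\WW}{\mathbb W}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\p}{\mathfrak p}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\pr}{pr}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A Lefschetz principle for complementary series]{A Lefschetz principle for complementary series of real reductive groups}
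\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a family of standard representations of a real reductive group we attach the graded affine Hecke algebra of the centralizer of its Langlands parameter. We prove that each real unitary spherical parameter of this algebra gives unitary Langlands quotients, subject to an explicit inequality. The inequality is automatic for minimal principal series of split groups, for spherical principal series of quasisplit groups, and for all standard families of complex groups and of classical groups. It cannot be omitted in general. In particular, in every type, the spherical unitary dual of a split $p$-adic group (with real infinitesimal character) equals that of the split real group and is contained in that of the complex group.
\end{abstract}

\maketitle

\section{Introduction}

This paper transports unitarity from graded affine Hecke algebras, and hence from $p$-adic groups, to real reductive groups of every type. For real infinitesimal character we show that the spherical unitary dual of a split $p$-adic group: (1) coincides with that of the split real group; (2) is contained in that of the complex group; and (3) reappears in the unitary dual of a real group wherever its dual group occurs as the centralizer of a tempered Langlands parameter. Statement (3) needs an additional inequality for certain families of exceptional real groups.

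The functors of Ciubotaru and Trapa \cite{CT}, like the petite $K$-types of Barbasch \cite{B2}, go the other way. They extract a unitary Hecke algebra module from finitely many $K$-types of a unitary spherical representation. Barbasch, Ciubotaru and Pantano \cite{BCP} extended this comparison to nonspherical principal series using the Hecke algebra of the good roots, and the introduction of \cite{CT} singles out both this setting and the exceptional groups for further study.

The direction considered here requires positivity on all $K$-types. It was known for spherical representations of split classical groups \cite{B3}, for minimal principal series of split orthogonal groups \cite{PPS}, and for generic spherical parameters in the cases treated in \cite{C2}. For complex classical groups it can be read from the classification \cite{B1}. For split exceptional groups, Adams, Miller, van Leeuwen and Vogan have determined the unitary quotients of minimal principal series by computer (see \cite{M}). Our theorem gives one construction for all of these settings. It also covers the complex exceptional groups and parabolic subgroups which are not minimal.

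Let $G_\R$ be the real points of a connected reductive group $G$, with maximal compact subgroup $K$. Fix a cuspidal parabolic subgroup $MAN$ and a discrete series $\xi$ of $M$. For $\nu\in\mf a^*$, let $\ol X^\R(\xi,\nu)$ be the sum of the irreducible subquotients of $X^\R(\xi,\nu)=\Ind(\xi\otimes e^\nu\otimes1)$ which contain a lowest $K$-type. For dominant $\nu$ these are the Langlands quotients. Let $\varphi$ be the Langlands parameter of $X^\R(\xi,0)$, and let $Z\subset G^\vee$ be the identity component of its centralizer. Then $\mf a^*$ is a Cartan subalgebra of $\z$. There is a $Z$-stable grading
\[
\g^\vee=\bigoplus_{k\in\Z}\g^\vee(k),\qquad \varphi(z)=(z/|z|)^k\ \text{ on }\g^\vee(k)\quad(z\in\C^\times).
\]

Let $\HH(Z)$ be the graded affine Hecke algebra with equal parameters whose principal series reduce on the hyperplanes $\alpha(\nu)=1$, for $\alpha$ a root of $Z$. Write $\ol X(\nu)$ for its irreducible spherical module. By \cite{BM}, for real $\nu$ the unitarity of $\ol X(\nu)$ is that of an unramified representation of a split $p$-adic group with dual root system that of $Z$. Given real $\nu$, choose $e$ generic in $\{x\in\z:[\nu,x]=x\}$. For a finite-dimensional $Z$-module $E$, let $d(E)$ be the largest eigenvalue of $\nu$ on $E/eE$.

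Our main result follows. Case (1) is Theorem \ref{t:qs}, and the rest is proved in Section \ref{s:final}.

\begin{theorem}\label{t:main}
Suppose that $\nu$ is real and $\ol X(\nu)$ is a unitary $\HH(Z)$-module. Then $\ol X^\R(\xi,\nu)$ is unitary provided that
\begin{equation}\label{e:hyp}
d(\g^\vee(k))<1+k/2\qquad\text{whenever }k\ge1\text{ and }\g^\vee(k)\ne0.
\end{equation}
Condition \eqref{e:hyp} holds automatically in each of the following cases.
\begin{enumerate}
\item $G_\R$ is quasisplit, $MAN$ is minimal, and the differential of $\xi$ vanishes on $\mf m\cap[\g,\g]$. This includes every minimal principal series of a split group.
\item $G_\R$ is a complex group, and $\xi$ is arbitrary.
\item $G_\R$ is $GL(n,\R)$, $GL(n,\mathbb H)$, $U(p,q)$, $SO(p,q)$, $SO^*(2n)$, $Sp(2n,\R)$ or $Sp(p,q)$, and $MAN$ and $\xi$ are arbitrary.
\end{enumerate}
\end{theorem}

For spherical representations of split groups the opposite implication is proved in \cite{B2}. We therefore obtain the equality of real and $p$-adic spherical unitary duals expected in \cite{B2,BCP}.

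\begin{cor}
Let $G$ be a split semisimple group of any type, and let $\nu$ be real. The spherical representation of $G(\R)$ with parameter $\nu$ is unitary if and only if the $\HH(G^\vee)$-module $\ol X(\nu)$ is. In that case the spherical representation of $G(\C)$ with infinitesimal character $(\nu,\nu)$ is unitary as well.
\end{cor}

Example \ref{ex:F4} shows that Theorem \ref{t:main} is false without \eqref{e:hyp}. We claim no converse beyond the one in the corollary.

The difficulty is that a real principal series has infinitely many reducibility hyperplanes in each root direction, and unitary parameters lie beyond many of them. We express the real intertwining operators through sheaves on the parameter space of \cite{ABV}, and take vanishing cycles along $e$. If $d(\g^\vee)<2$, the vanishing cycles are supported inside the parameter space of the Hecke algebra, and the additional hyperplanes disappear. Unitarity of $\ol X(\nu)$ turns out to force this inequality. The use of a Whittaker functor follows ideas of Soergel and of Bezrukavnikov--Vilonen \cite{BV}. The description of principal series by hyperbolic stalks is modelled on Ginzburg--Riche \cite{GR}.

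Besides general theory, we rely on two substantial results. One is the classification of unitary spherical $\HH(Z)$-modules, used only through Theorem \ref{t:class}. The other is the unitarity of unipotent Arthur packets, which is the work of many authors and is assembled in \cite{AIMV}.

\section{Unitary spherical parameters for Hecke algebras}\label{s:2}

We first put the known classification in the form we need. We then deduce the bounds on $d$ (Proposition \ref{p:bound}) on which the later sections rest.

\subsection{Walls}\label{s:walls}
Let $Z$ be any connected complex reductive group, and fix an $\mf{sl}_2$-triple $(e,h,e^-)$ in $\z$. Decompose a $Z$-module as $E=\bigoplus_n V_n\otimes E^{(n)}$, where $V_n$ is the irreducible $\mf{sl}_2$-module of dimension $n+1$. Let $\mf c$ be a Cartan subalgebra of the centralizer $\z^{(0)}$, with torus $C$ and Weyl group $W_e$. For real $\eta\in\mf c$, the largest eigenvalue of $h/2+\eta$ on $E/eE$ is
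\begin{equation}\label{e:d}
d(E)=\max\{\beta(\eta)-n/2\;:\;\beta\text{ a weight of $\mf c$ on }E^{(n)}\}.
\end{equation}
We use this as the definition of $d(E)$ for any pair $(e,\eta)$.

A \emph{wall} is a hyperplane $\beta=1+n/2$ in $\mf c$, where $\beta$ is a weight of $\z^{(n)}$. In particular $\gamma=\pm1$ is a wall for every root $\gamma$ of $\z^{(0)}$. The element $e$ lies in the open orbit of the $1$-eigenspace of $h/2+\eta$ exactly when $\eta$ is on no wall. So every real $\nu$ is conjugate to some $h/2+\eta$ with $\eta$ on no wall.

\subsection{Accessible parameters}
The next definition records an alternating sequence of unitary inductions and deformations.

\begin{definition}\label{d:acc}
A real $\eta\in\mf c$ is \emph{accessible} if there are mutually orthogonal roots $\gamma_1,\dots,\gamma_r$ of $\z^{(0)}$ and points $0=\eta_0,\eta_1,\dots,\eta_r=\eta$ such that, for each $j\geq1$:
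\begin{enumerate}
\item $\eta_j$ lies in the real span of $\gamma_1^\vee,\dots,\gamma_j^\vee$;
\item the segment $[\eta_{j-1},\eta_j]$ meets no wall whose weight $\beta$ lies in the span of $\gamma_1,\dots,\gamma_j$.
\end{enumerate}
\end{definition}

\begin{theorem}[\cite{B3,BC1,BC2,C1}]\label{t:class}
Let $Z$ be simple. Suppose that $\eta$ is on no wall and $\ol X(h/2+\eta)$ is unitary. Then $\eta$ is accessible, with one exception. In the exception $Z=E_8$, $e$ is of type $4A_1$, $\z^{(0)}=\mf{sp}(8)$, and the dominant coordinates $0\le a_1\le\dots\le a_4$ of $\eta$ satisfy
\begin{equation}\label{e:region}
\begin{gathered}
a_1+a_4<1,\qquad a_2+a_3<1<a_2+a_4,\\
-a_1+a_3+a_4<\tfrac32<a_1+a_3+a_4.
\end{gathered}
\end{equation}
\end{theorem}

Here is the translation from the sources, which are summarized in \cite{BCP}. For $e=0$, each unitary region either lies in the span of the coroots of a proper Levi subgroup or has a face on a hyperplane $\gamma=0$. There it is unitarily induced, so induction on the rank gives accessibility. For other $e$ the unitary set is the one attached to the zero orbit of $\z^{(0)}$, apart from a short list of orbits in $F_4$, $E_7$ and $E_8$ whose regions are tabulated. Each tabulated region other than \eqref{e:region} again meets a hyperplane $\gamma=0$ in parameters which are unitary for a proper Levi subgroup.

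For reductive $Z$, a real unitary parameter has no central component, and the theorem applies to each simple factor.

\begin{lemma}\label{l:cube}
An accessible $\eta$ can be written $\frac12\sum x_i\gamma_i^\vee$, with all $|x_i|<1$ and with $\gamma_i$ strongly orthogonal roots of $\z^{(0)}$.
\end{lemma}

\begin{proof}
We have $\gamma_i(\eta_{i-1})=0$, and from $\eta_{i-1}$ onward the path avoids $\gamma_i=\pm1$. So $|\gamma_i(\eta)|<1$. Suppose that $i<j$ and $\gamma_i\pm\gamma_j$ are roots. These long roots take the value $\gamma_i(\eta_{j-1})\in(-1,1)$ at $\eta_{j-1}$, and they remain in $(-1,1)$ afterwards. Replace the pair $\gamma_i,\gamma_j$ by $\gamma_i\pm\gamma_j$, and repeat.
\end{proof}

\subsection{Two bounds}

\begin{prop}\label{p:bound}
Let $\eta$ be accessible, and let $\wt Z\supset Z$ be connected reductive.
\begin{enumerate}
\item If $\z$ is the fixed algebra of an involution of $\wt\z$ (possibly trivial), then $d(\wt\z)<2$.
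\item If $Z$ is a proper Levi subgroup of $\wt Z$, then $d(\wt\z/\z)<3/2$.
\end{enumerate}
For the orbit $4A_1$ we also have $d(\mf e_8)<2$ on the region \eqref{e:region} and at $(\frac12,\frac12,\frac12,\frac12)$.
\end{prop}

\begin{proof}
Take the $\gamma_i$ of Lemma \ref{l:cube}. Let $b_n(E)$ be the maximum of the integers $\sum_i|\beta(\gamma_i^\vee)|$ over the weights $\beta$ of $E^{(n)}$, and let $b(E)=\max_n b_n(E)$. By \eqref{e:d}, if $m>0$ and $b_n(E)\le n+m$ for all $n$, then $d(E)<m/2$. We want this with $m=4$ in (1) and $m=3$ in (2).

\emph{The terms with $n=0$.} In both situations the nonzero weights of $\mf c$ on $\wt\z^{(0)}$ form a root system, possibly nonreduced, which contains the $\gamma_i$. Bessel's inequality gives
\[
\sum_i|\beta(\gamma_i^\vee)|\le\sum_i\beta(\gamma_i^\vee)\gamma_i(\beta^\vee)\le4.
\]
The last inequality is strict in (2), since there $\beta$ is not in the span of the $\gamma_i$. This settles $n=0$. It is therefore enough to have, for $n>0$, $b_n\le5$ in (1) and $b_n\le4$ in (2).

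\emph{Classical factors.} The number $b$ is subadditive on tensor products. It is at most $1$ for the defining module in types $A$ and $C$, and at most $2$ for that of $\mf{so}(N)$.

For a spin module of $\mf{so}(N)$ we have $b\le N/3$. To see this, suppose that a part $l$ occurs $r$ times in the partition of $e$. In the corresponding factor $\mf{so}(r)$ or $\mf{sp}(r)$ of $\z^{(0)}$, the absolute values of the coordinates of $\frac12\sum\pm\gamma_i^\vee$ add up to at most $\lfloor(r+1)/4\rfloor$ or $r/4$, respectively. Each coordinate is repeated $l$ times in $\mf{so}(N)$. So this part contributes at most $lr/3$ to $b$.

Suppose now that the factors of $Z$ are classical. In (1), each irreducible summand of $\wt\z$ is one of the following:
\begin{itemize}
\item a constituent of a product of at most two defining modules or their duals;
\item a constituent of a product of at most four such modules of types $A$ and $C$;
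\item a spin module with $N\le16$, or a spin module of $\mf{so}(12)$ tensored with $\C^2$.
\end{itemize}
In every case $b\le5$. In (2), each irreducible summand is the first graded piece of a maximal parabolic subalgebra. It is one of the following:
\begin{itemize}
\item a constituent of a product of at most three defining modules of types $A$ and $C$, or their duals;
\item the product of an orthogonal defining module with one of type $A$;
\item a spin module with $N\le14$, or a spin module of $\mf{so}(10)$ tensored with $\C^2$ or $\C^3$.
\end{itemize}
In every case $b\le4$.

\emph{Exceptional factors.} It remains to treat their adjoint modules, together with $\mathbf{26}$, $\mathbf{27}$, $\mathbf{56}\otimes\C^2$ in (1), and $\mathbf{27}$, $\mathbf{27}\otimes\C^2$, $\mathbf{56}$ in (2). Let $J$ be the sum of the Dynkin indices of those $\gamma_i$ which lie in the exceptional factor. Give long roots squared length $2$. If the weights of $E$ have squared length at most $c$, then
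\[
b_n(E)<\sqrt{2cJ}\qquad(n>0,\ J>0).
\]
This is the Cauchy--Schwarz inequality; it is strict because $h$ is orthogonal to the $\gamma_i^\vee$. So $J\le9$ gives $b_n\le5$ for adjoint modules and for $\mathbf{26}$. The tables of centralizers \cite{LT} give $J\le9$ in $G_2$ and $F_4$, and $J\le6$ in $E_6$. In $E_8$ they give $J\le9$ except for the following five orbits, where superscripts are Dynkin indices.
\[
\begin{array}{|c|c|l|}\hline
e&\z^{(0)}&\text{weights on }\mf e_8\\ \hline
A_2+2A_1&B_3+A_1^{6}& b\le6;\ \ \mf e_8^{(1)}=\mathbf 8\otimes\mathbf 4,\ b_1\le2+3\\
A_4+A_2&A_1+A_1^{15}& b\le6;\ \ n\text{ is even}\\
A_4+A_2+A_1&A_1^{15}& b_4\le6;\ \ b_n\le5\text{ for }n\ne4\\
A_4+A_3&A_1^{10}& b\le5\\
A_3+A_2+A_1&A_1+A_1^{24}&\text{see below}\\ \hline
\end{array}
\]
The first four rows satisfy $b_n\le n+4$. Thus, apart from the last row, $b_n(\mf e_8)\le n+4$ for every strongly orthogonal set.

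For $E_7$, adjoin to the $\gamma_i$ the root of the commuting $A_1\subset E_8$. Since $\mf e_8=\mf e_7\oplus\mf{sl}_2\oplus(\mathbf{56}\otimes\C^2)$, we get $b_n(\mf e_7)\le n+4$ and $b_n(\mathbf{56})\le n+3$.

For $A_3+A_2+A_1$, in $E_7$ or $E_8$, let $\gamma$ be the root of index $24$. It defines the grading of $E_7$ by the branch node. The weights on $\mf e_7$ and $\mathbf{56}$ are $j\gamma$ with $|j|\le4$ and $|j|\le3$, respectively. The piece $j=4$ is $V_2$, so $4\gamma=2$ is a wall. Accessibility therefore gives $|\gamma(\eta)|<\frac12$, and $d(\mf e_7)<2$ and $d(\mathbf{56})<\frac32$ follow directly. For every orbit, $d(\mathbf{56}\otimes\C^2)\le d(\mathbf{56})+\frac12<2$.

For $E_6$ we have $c=4/3$ on $\mathbf{27}$, so $b_n(\mathbf{27})\le3$ for $n>0$. The same holds for $n=0$ by Bessel's inequality in $E_7$. Hence $b(\mathbf{27}\otimes\C^2)\le4$.

Finally, for $4A_1$ the weights of $\mf e_8^{(n)}$ are signed sums of at most two coordinates, or of three distinct coordinates when $n=1$. At the points in question all $a_i<1$ and $a_2+a_3\le1$. This gives the last assertion.
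\end{proof}

\section{A geometric model for principal series}\label{s:3}

In this section we encode the intertwining operators on a $K$-type in a single map of free modules. Theorem \ref{t:model} identifies that map with one coming from equivariant cohomology.

\subsection{Gram maps}\label{s:gram}
Throughout Sections \ref{s:3} and \ref{s:4} we are in case (1) of Theorem \ref{t:main}, and we write $\delta$ for the character $\xi$. We also assume that the center of $G$ is an induced torus. Then $G^\vee$ has simply connected derived group and $G_\R$ maps onto the real points of the adjoint group. Levi subgroups inherit these assumptions.

The group $\varphi(\C^\times)$ is central, and we suppress the corresponding central summand of infinitesimal characters. The involution $\sigma=\Ad\varphi(j)$ has fixed algebra $\z$. It preserves the dual torus $T^\vee$ and a Borel subgroup containing it. Its fixed space on $\operatorname{Lie}T^\vee=\mf h^*$ is $\mf a^*$, the Lie algebra of a torus $A^\vee$. Positive systems $\mf b$ for the roots of $A^\vee$ in $\g^\vee$ index the minimal parabolic subgroups containing $MA$. Write $X_{\mf b}(\nu)$ for the corresponding principal series.

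We use the following standard facts \cite{V1,D,KR}. There is one class of Whittaker data, unitary principal series are irreducible, and $X_{\mf b}(\nu)$ has a unique lowest $K$-type $\mu$. It is cyclic if $\operatorname{Re}\nu$ is dominant, and cocyclic if $\operatorname{Re}\nu$ is antidominant. For a $K$-type $\tau$ put $P_\tau=U(\g)\otimes_{U(\mf k)}\tau$, and put $P=P_\mu$ and $R=S(\mf a)$. Then $\operatorname{End}P=R^{W_Z}$, where $W_Z$ is the Weyl group of $Z$. The multiplicity spaces of $P$ are finite projective modules over this ring. The fiber of $P$ at $\nu$ is $X_{\mf b}(\nu)$, for any $\mf b$ making $\operatorname{Re}\nu$ dominant.

Fix a real $s\in\mf a^*$. Let $\wh R$ and $\wh E$ be the completions of $R$ and $R^{W_Z}$ at $s$.

\begin{definition}
For a finitely generated projective module $Q$, the \emph{Gram map}
\[
\Gamma_Q:\Hom(Q,P)\longrightarrow\Hom(P,Q)^\vee
\]
is the map given by composition, completed at $s$. Here $\vee$ is the $\wh E$-dual. Write $\Gamma_\tau$ for $\Gamma_{P_\tau}$. The same definition, with $P=\HH(Z)\otimes_{\C[W_Z]}1$ and $Q=\HH(Z)$, gives a map $\Gamma_{\HH}$.
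\end{definition}

\subsection{Induced representations as lattices}\label{s:lat}
Let $\Gamma:B\to B'$ be a map of finite free $\wh E$-modules. Assume that over $\wh R$ it is invertible off the root hyperplanes $\alpha=\alpha(s)$ with $\alpha(s)\ne0$. Define $I_{\mf b}(\Gamma)$ to be the reflexive $\wh R$-lattice between $B\otimes\wh R$ and $B'\otimes\wh R$ with the following property. For $\alpha\in\mf b$, along $\alpha=\alpha(s)$ it agrees with $B$ if $\alpha(s)>0$ and with $B'$ if $\alpha(s)<0$.

Now suppose $s=h/2+\eta$ as in Section \ref{s:walls}, with $h$ and $\mf c$ in $\mf a^*$. We allow $\eta$ to lie on walls. Let $\mc O$ be the completed local ring of $\mf c$ at $\eta$. Let $L_0\subset G$ be the real Levi subgroup dual to the centralizer of $\mf c$. Its parabolic subgroups are indexed by the positive systems $\p$ for the weights of $\mf c$.

Extend $\p$ to $\mf b$ and $\mf b'$ so that $h$ is respectively dominant and antidominant for $L_0$. Set
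\[
I_\p(\Gamma)=\operatorname{image}\bigl(I_{\mf b}(\Gamma)\otimes\mc O\to I_{\mf b'}(\Gamma)\otimes\mc O\bigr).
\]
Over the fraction field of $\mc O$ this is the image of $\Gamma$. Hence the $I_\p(\Gamma)$ form a system of lattices in one vector space. The system is additive in $\Gamma$.

Let $\pi=\ol X^\R_{L_0}(\delta,h/2)$. It belongs to the $L$-packet inside the unipotent Arthur packet defined by $\varphi$ and $(e,h,e^-)$. So it is unitary \cite{AIMV}, and its annihilator is a maximal ideal \cite[Corollary 27.13]{ABV}.

\begin{lemma}\label{l:lat}
The lattice $I_\p(\Gamma_\tau)$ is the completion at $\eta$ of the family of spaces $\Hom_K(\tau,\Ind_\p(\pi\otimes e^{\eta'}))$, $\eta'\in\mf c$. The identifications of the generic fibers are the intertwining operators normalized to be $1$ on $\mu$. The analogous statement holds for $\Gamma_\HH$.
\end{lemma}

\begin{proof}
The map $\Gamma_\tau$ factors through the free module $\Hom_K(\tau,X_{\mf b})$. At a generic point of $\alpha=\alpha(s)$, the rank one operators for all other root directions are invertible. So there $X_{\mf b}$ is isomorphic to a dominant principal series if $\alpha(s)\ge0$, and to an antidominant one if $\alpha(s)\le0$. Along any other divisor it is isomorphic to both. Cyclicity and cocyclicity of $\mu$ now identify this module with $I_{\mf b}(\Gamma_\tau)$. The rest follows by induction in stages, since $\pi$ is the image of the long intertwining operator for $L_0$. The Hecke algebra case is identical.
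\end{proof}

\subsection{The model}
Write $\g^\vee_i$ for the $i$-eigenspace of $\operatorname{ad}s$. Let $\mc G$ be the centralizer of $\exp(2\pi\sqrt{-1}\,s)$. Let $\mc P\subset\mc G$ be the parabolic subgroup with Lie algebra $\bigoplus_{i\in\Z_{\ge0}}\g^\vee_i$, and let $\mc N$ be the opposite unipotent radical. As in \cite{ABV}, put
\[
y=\exp(\pi\sqrt{-1}\,s)\,\varphi(j),\qquad\mc K=(G^\vee)^y.
\]
The groups $\mc G$ and $\mc K$ are connected, by Steinberg's theorem and our assumption on the center. The element $y$ acts on $\g_i^\vee$ by $(-1)^i\sigma$, and $A^\vee$ is a maximal torus of $\mc K$. Set
\[
U=\{u\in\operatorname{Lie}\mc N:\ y(u)=-u\}=U_1\oplus U',
\]
where $U_1=\z\cap\g^\vee_{-1}$ and $U'$ is the part in degrees at most $-2$. Multiplication identifies $(\mc N\cap\mc K)\times\exp U$ with $\mc N$. Thus $U$ is a slice to the closed $\mc K$-orbit through the base point of $\mc G/\mc P$.

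The centralizer $Z_s$ of $s$ in $Z$ acts on $U$. For a semisimple $Z_s$-equivariant complex $F$ on $U$ or on $U_1$, let
\[
\Gamma_F:H_{Z_s}(i_0^!F)\longrightarrow H_{Z_s}(i_0^*F)
\]
be the completed map from costalk to stalk at $0$. We identify the completion of $H_{Z_s}(\mathrm{pt})$ with $\wh E$ by translating $0$ to $s$. All our semisimple complexes underlie pure Hodge modules. Since $A^\vee$ contracts $U$, the costalk and stalk are pure, so both modules are free.

\begin{theorem}\label{t:model}
\begin{enumerate}
\item Each $\Gamma_\tau$ is a direct summand of some $\Gamma_F$, where $F$ is the restriction to $U$ of a semisimple $\mc K$-equivariant complex on $\mc G/\mc P$.
\item We have $\Gamma_\HH\simeq\Gamma_{\mc S}$ for a semisimple complex $\mc S$ on $U_1$. Every simple $Z_s$-equivariant perverse sheaf with nonzero stalk at $0$ occurs in $\mc S$.
\end{enumerate}
\end{theorem}

Part (2) is due to Lusztig. The completion of $\HH(Z)$ at $s$ is the completed equivariant Ext algebra of the Springer complex $\mc S$ on $U_1$ \cite{L1}. The skyscraper sheaf $\C_0$ corresponds to $\ol X(s)$, whose projective cover is the completion of $P$. A simple sheaf with nonzero stalk at $0$ has nonzero Ext with $\C_0$. By orthogonality of cuspidal supports it then occurs in $\mc S$ \cite{L2}.

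\subsection{Proof of Theorem \ref{t:model}(1)}
We may assume that $\tau$ occurs in $P$. Then $P_\tau$ is a summand of $P\otimes V$ for an algebraic representation $V$ of $G$. For $s'\in\mf a^*$ let $\wh R_{s'}$ be the completion of $R$ at $s'$, and put $\wt P_{s'}=P\otimes_{R^{W_Z}}\wh R_{s'}$ and $\wt P=\wt P_s$. It suffices to treat the summand $Q$ of $\wt P_{s'}\otimes V$ with generalized infinitesimal character $s$.

Let $\wh S$ be the completion of $S(\mf h)$ at $s$. It is finite and free over the completed center of $U(\g)$, and it maps onto $\wh R$. Let $\wt Q$ be obtained from $Q$ by extending scalars from this center to $\wh S$.

\emph{Step 1: the Whittaker module.} Let $\Wh(X)$ be the dual of the space of continuous Whittaker functionals on the smooth globalization of $X$. This functor is exact, and it is one-dimensional on principal series \cite{CHM}. Extend it to completed modules by taking limits. Then $\Wh(\wt P_{s'})\simeq\wh R_{s'}$.

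A dominant principal series has no nonzero submodule killed by $\Wh$ \cite[Section 6]{CS}. By adjunction, neither has its tensor product with $V$. Under $\Wh$, tensoring with $V$ becomes tensoring over the center with the Kostant--Whittaker bimodule $\kappa_V$ of \cite{BF}.

Put $\WW=\Wh(\wt Q)$. It is free over $\wh R_{s'}$. Generically it is a sum of pieces indexed by the affine maps
\[
x(\nu)=w(\nu+\chi),\qquad x(s')=s,
\]
where $w$ is in the Weyl group of $G$ and $\chi$ is in the weight lattice. The piece $x$ has rank $\dim V_\chi$, and $\wh S$ acts on it through $x$. Call $x$ \emph{admissible} if $w$ commutes with $\sigma$ and carries the character $\delta e^\nu\otimes\chi$ of $MA$ to $\delta e^{x(\nu)}$. Let $\WW'$ be the largest submodule of $\WW$ involving only admissible pieces, and let $\WW''$ be the largest such torsion-free quotient. We compute $\WW'\to\WW''$ in two ways.

\emph{Step 2: representations.} Applying $\Wh$ gives maps
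\[
\Hom_{\wh S}(\wt P,\wt Q)\longrightarrow\WW\longrightarrow\Hom_{\wh R}\bigl(\Hom_{\wh S}(\wt Q,\wt P),\wh R\bigr).
\]
The statement about submodules in Step 1 shows that the first map is injective modulo the maximal ideal of $\wh R_{s'}$. So it is split injective. Applied to the fiber of $\wt P$, the same statement shows that the second map is onto modulo the maximal ideal of $\wh R$. So it is onto.

For generic $\nu$, the module $X_{\mf b}(\nu)\otimes V$ is the direct sum of the irreducible principal series of the characters $\delta e^\nu\otimes\chi$, with multiplicities $\dim V_\chi$. Therefore both outer modules consist generically of exactly the admissible pieces. They are $\WW'$ and $\WW''$.

Let $a_i,a_i^*$ be dual bases of $\wh S$ as a Frobenius algebra over the completed center. Let $\mathrm{tr}$ generate $\Hom_{\wh E}(\wh R,\wh E)$ over $\wh R$. These choices identify $\Hom_{\wh S}(\wt P,\wt Q)$ with $\Hom(P,Q)\otimes_{\wh E}\wh R$. They identify $\WW'\to\WW''$ with the transpose of $\Gamma_Q\otimes\wh R$, multiplied by the scalar
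\[
\epsilon=\sum_i\mathrm{tr}(a_i|_{\mf a^*})\,a_i^*|_{\mf a^*}.
\]
This scalar does not depend on $Q$.

\emph{Step 3: sheaves.} If no $x$ is admissible there is nothing to prove. Otherwise fix an admissible $x_0$; it commutes with $\sigma$. The other maps are $ux_0$, with $u$ in the Weyl group of $\mc G$ acting about the point $s$. The character $\delta e^s$ has parameter $(s,y)$, and tensoring with $\chi$ changes it to $(s+\chi,y)$. Hence $ux_0$ is admissible exactly when $u$ has a representative centralizing $y$, that is, when $u$ lies in the Weyl group of $\mc K$.

By \cite[Theorem 6]{BF}, $\kappa_V$ is the equivariant cohomology of the Satake sheaf of $V$ on the affine Grassmannian of $G^\vee$, with the loop rotation parameter set to $1$. Localize at $(s',1)$ by hyperbolic restriction \cite{Br}, and translate by $x_0$. The component of the fixed locus with infinitesimal character $s$ becomes $\mc G/\mc P$. So $\Wh(Q)$ is the completion of $H_{A^\vee}(\mc G/\mc P,F_0)$, where $F_0$ is semisimple and equivariant for a $\sigma$-stable Borel subgroup $\mc B'\supset T^\vee$ of $\mc G$.

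Average $F_0$ from $\mc K\cap\mc B'$ to $\mc K$. This is a proper direct image, so the result $F$ is semisimple. Choose a $\sigma$-stable Borel subgroup $\mc B$ with $T^\vee\subset\mc B\subset\mc P$, and pull $F$ back to $\mc Y=\mc G/\mc B$. Then $\WW$ is the completion of $H_{\mc K}(\mc Y,F)$. The admissible pieces are the contributions of the $A^\vee$-fixed points in the closed orbit $i:O=\mc K\cdot o\to\mc Y$, where $o$ is the base point.

We claim that $H_{\mc K}(\mc Y,F)\to H_{\mc K}(O,i^*F)=H_{A^\vee}(F_o)$ is onto. By purity, $H_{\mc K}(\mc Y,F)\to H(\mc Y,F)$ is onto. The torus $A^\vee$ contracts the open cell to $o$, so the cohomology of the cell is the pure complex $F_o$. Cohomology with supports in the complement of the cell has weights at least those of $F$. Hence $H(\mc Y,F)\to H(F_o)$ is onto. Since $S(\mf h)$ acts on $H_{A^\vee}(F_o)$ through its quotient $R$, Nakayama's lemma proves the claim.

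Dually, $H_{\mc K}(O,i^!F)\to H_{\mc K}(\mc Y,F)$ is split injective over $H_{\mc K}(\mathrm{pt})$. So $\WW'\to\WW''$ is the completion of $H_{\mc K}(O,i^!F)\to H_{\mc K}(O,i^*F)$. A slice to $O$ is the product of $U$ with a vector space in $\mc P/\mc B$, along which $F$ is constant. Thus this map is $\epsilon'\,\Gamma_{F|_U}\otimes\wh R$, where the Euler class $\epsilon'\ne0$ does not depend on $Q$.

\emph{Step 4: comparison.} Take $V$ trivial and $s'=s$. Then $\Gamma_Q$ and $\Gamma_{F|_U}$ are both invertible, so $\epsilon/\epsilon'$ is a unit. For general $Q$ we may therefore cancel the scalars. We find that the transpose of $\Gamma_Q$ is isomorphic to $\Gamma_{F|_U}$ over $\wh R$. Since $\wh R$ is finite free over $\wh E$, the Krull--Schmidt theorem gives an isomorphism over $\wh E$. Transposition replaces $F$ by its Verdier dual, and the theorem follows. \qed

\section{Vanishing cycles and intertwining operators}\label{s:4}

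Retain $s=h/2+\eta$ as in Section \ref{s:lat}. Throughout this section assume that
\begin{equation}\label{e:two}
d(\g^\vee)<2 .
\end{equation}
Equivalently, all eigenvalues of $s$ on the centralizer of $e$ exceed $-2$. Define $f(u)=\langle e,u\rangle$ on $U$, using a $\sigma$-invariant nondegenerate invariant form. This function is $C$-invariant and factors through $U_1$. Let $\Phi$ be the perverse exact functor of vanishing cycles of $f$.

\subsection{Support and lattices}
Let $F$ be a complex on $U$ as in Theorem \ref{t:model}(1), or a semisimple $Z_s$-equivariant complex on $U_1$.

\begin{lemma}\label{l:supp}
The complex $\Phi F$ is supported on $U^e=\{u\in U:[e,u]=0\}$. This space lies in $U_1$ and has no nonzero $C$-fixed vector. It is zero if $\eta$ is on no wall.
\end{lemma}

\begin{proof}
The function $f$ extends to the additive character $n\mapsto\langle e,\log n\rangle$ of the open cell $\mc N$, which is trivial on $\mc N\cap\mc K$. The moment map sends its differential at $n$ to $\Ad(n)e$. This covector can lie in the singular support of a $\mc K$-equivariant complex only if $y$ acts on $\Ad(n)e$ by $-1$. For $n=\exp u$ with $u\in U$, we have $y(\Ad(n)e)=-\Ad(n^{-1})e$. So the condition reads $\Ad(\exp2u)e=e$, that is, $[e,u]=0$. On $U_1$, the conormal condition for $Z_s$ is also $[e,u]=0$.

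By \eqref{e:two}, $U^e\subset U_1$. On the $C$-fixed part of the centralizer of $e$, the element $s$ acts as $h/2$, with nonnegative eigenvalues. Finally, $U^e\neq0$ means that $\beta(\eta)+n/2=-1$ for a weight $\beta$ of $\z^{(n)}$. This is the wall of $-\beta$.
\end{proof}

Let $F_\p$ be the hyperbolic restriction of $F$ to the $C$-fixed subspace, with the $!$-restriction taken along the weights in $-\p$. It is semisimple \cite{Br}. Put
\[
J_\p(F)=H_C(\Phi F_\p)\otimes\mc O.
\]
Hyperbolic restriction commutes with $\Phi$ \cite{R}. So, by the localization theorem, the $J_\p(F)$ form a system of lattices in the generic fiber of $H_C(\Phi F)\otimes\mc O$. This system depends only on the $C$-equivariant complex $\Phi F$ on $U^e$.

\begin{prop}\label{p:summand}
The system $(I_\p(\Gamma_F))_\p$ is a direct summand of the system $(J_\p(F))_\p$. It is the part contributed by the summands of $F_\p$ which are shifts of $\C_0$.
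\end{prop}

\begin{proof}
The $A^\vee$-equivariant hyperbolic stalk of $F$ for $\mf b$ is a free module between the costalk and the stalk. Localize at a generic point of $\ker\alpha$, with $\alpha\in\mf b$. Only the weights of $U$ proportional to $\alpha$ survive. Along them we have taken the $!$-restriction if $\alpha(s)>0$ and the $*$-restriction if $\alpha(s)<0$. So this hyperbolic stalk is $I_{\mf b}(\Gamma_F)$.

Restricting in stages, $I_{\mf b}\to I_{\mf b'}$ is the map from the costalk to the stalk of $F_\p$. Now specialize to $C$, which acts trivially on the support of $F_\p$. For a simple perverse sheaf other than $\C_0$, the costalk at $0$ lies in positive degrees and the stalk in negative degrees. Hence $I_\p(\Gamma_F)$ is the $\C_0$-isotypic part of $F_\p$, tensored with $\mc O$.

It remains to see that these summands are compatible as $\p$ varies. By Lemma \ref{l:supp}, $\Phi F_\p$ is supported at $0$. So $\Phi$ sends each simple perverse constituent of $F_\p$ to a vector space in degree zero. It therefore kills all Ext classes of positive degree between such constituents. The localization isomorphism between $F_\p$ and $F_{\p'}$ is a matrix of ordinary Ext classes, with rational functions on $\mf c$ as coefficients. After applying $\Phi$ only the classes of degree zero remain, and these preserve isotypic parts.

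For the same reason the natural map $H_C(i_0^!F)\to J_\p(F)$ lands in the $\C_0$-isotypic part. It agrees there with the map from $B$ to $I_\p(\Gamma_F)$. So the two identifications of generic fibers coincide.
\end{proof}

\subsection{Operators away from the walls}\label{s:ops}
Fix $\p$, and realize $I(\eta')=\Ind_\p(\pi\otimes e^{\eta'})$ in the compact picture, with the inner product coming from $\pi$. For generic $\eta'$ it is irreducible. For $w\in W_e$, let
\[
A(w,\eta'):I(\eta')\longrightarrow I(w\eta')
\]
be the rational family of intertwining operators which is $1$ on $\mu$. The element $w$ lifts to an element of $W_Z$ fixing $h$, and hence $\pi$. So $A(w,\eta')$ is the transition from $I_\p$ to $I_{w^{-1}\p}$, followed by a constant isomorphism. By uniqueness these operators satisfy the cocycle relation and are compatible with induction in stages. Also $A(w,\eta')^*=A(w^{-1},-w\eta')$ for real $\eta'$.

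\begin{prop}\label{p:ops}
Assume \eqref{e:two}, and suppose that $\eta$ is on no wall.
\begin{enumerate}
\item Each $A(w,\cdot)$ is regular and invertible at $\eta$.
\item If $\gamma$ is a root of $\z^{(0)}$ with $\gamma(\eta)=0$, then $A(s_\gamma,\eta)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $F$ as in Theorem \ref{t:model}(1). Since $\Phi F$ is supported at $0$, all the $J_\p(F)$ coincide. Part (1) follows from Proposition \ref{p:summand} and Lemma \ref{l:lat}.

For (2), let $C'$ be the connected group generated by $C$ and the root $SL(2)$ of $\gamma$. It lies in $Z_s$ and fixes $f$. Thus $\Phi F$ is a sum of shifted $C'$-equivariant skyscraper sheaves. So $s_\gamma$ acts semilinearly on $J_\p(F)$, and trivially on its special fiber. It fixes the image of $H_{Z_s}(i_0^!F)$, and that image spans $I_\p(\Gamma_F)$ generically. The operator $A(s_\gamma,\cdot)$ is also semilinear and fixes the image of $\Hom_K(\tau,P)$. Hence the two agree on the summand $I_\p(\Gamma_\tau)$.
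\end{proof}

\subsection{Operators on the walls}
On the walls, the real operators can be compared directly with those of the Hecke algebra.

\begin{prop}\label{p:push}
Assume \eqref{e:two}. Let $F$ be a simple perverse sheaf on $U$ coming from a $\mc K$-equivariant one. Then there is a semisimple $Z_s$-equivariant perverse sheaf $F'$ on $U_1$ with $\Phi F'\simeq\Phi F$.
\end{prop}

\begin{proof}
Let $\pr:U\to U_1$ be the projection. We first show that $\Phi$ commutes with $\pr_!$ and $\pr_*$ on $F$. Choose a cocharacter of $A^\vee$ acting on $\g^\vee_{-i}$ with weight $mi$, where $m>0$. Use it to compactify $U'$ to a weighted projective stack. We must show that the $!$- and $*$-extensions of $F$ have no vanishing cycles at infinity.

A smooth chart at infinity consists of triples $(u_1,u',t)$ with $u'\neq0$. For $t\ne0$ such a triple represents $(u_1,t^{-1}\cdot u')$. By equivariance our sheaf is there the pullback of $F$ under
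\[
q(u_1,u',t)=(t^mu_1,u').
\]
The point $(0,u')$ is not in $U^e$. By the proof of Lemma \ref{l:supp}, some element of $\operatorname{Lie}\mc K$ differentiates $f$ nontrivially there. Project its vector field to $U$ along $\mc N\cap\mc K$. We get a field $v=(v_1,v')$ whose local flow preserves $F$, with $vf\ne0$ at $(0,u')$.

The field $(v_1\circ q,\;t^m\,v'\circ q,\;0)$ is regular at $t=0$ and lifts $t^mv$. Its flow preserves both extensions, and it differentiates $f$ nontrivially at $(u_1,u',0)$. So the vanishing cycles at that point are zero.

Since $\Phi F$ is supported in $U_1$, it follows that $\Phi\pr_!F\to\Phi\pr_*F$ is an isomorphism and that both sides are $\Phi F$. Let $F'$ be the image of ${}^pH^0\pr_!F\to{}^pH^0\pr_*F$. The functor $\pr_!$ does not raise weights and $\pr_*$ does not lower them. So $F'$ is pure, hence semisimple. Exactness of $\Phi$ gives $\Phi F'\simeq\Phi F$.
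\end{proof}

\begin{cor}\label{c:wall}
Assume \eqref{e:two}, and suppose that $Z=E_8$ and $e$ is principal in a Levi subalgebra. Then each system $(I_\p(\Gamma_\tau))_\p$ is a direct summand of a sum of copies of $(I_\p(\Gamma_\HH))_\p$.
\end{cor}

\begin{proof}
By Theorem \ref{t:model}(1) and Propositions \ref{p:summand} and \ref{p:push}, the first system is a summand of $(J_\p(F'))_\p$ for some semisimple $F'$ on $U_1$. The $C$-fixed subspace of $U_1$ is the sum of the negative simple root spaces of the Levi subalgebra. Since $E_8$ is adjoint, the simple $A^\vee$-equivariant perverse sheaves on it are the constant sheaves on coordinate subspaces. The function $f$ is nonzero on each coordinate line, so $\Phi$ kills all of these except $\C_0$. Thus $J_\p(F')=I_\p(\Gamma_{F'})$. Now apply Theorem \ref{t:model}(2).
\end{proof}

\section{Hermitian forms}\label{s:5}

We now prove Theorem \ref{t:main}. The quasisplit case comes first. The general case follows from it by cohomological induction, in a range which need not be weakly good.

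\subsection{A lemma on Hermitian matrices}
Let $\mc O=\C[[x_1,\dots,x_r]]$, with conjugation fixing the $x_i$. Call a Hermitian matrix over $\mc O$ \emph{positive along} $v\in\R^r$ if substituting $x=tv$ makes it positive definite, with $t$ a positive infinitesimal.

\begin{lemma}\label{l:KS}
Let $T$ and $T'$ be Hermitian matrices over $\mc O$. Suppose that $T$, as a map of free modules, is isomorphic to a direct summand of a sum of copies of $T'$. If $T'$ is positive along $v_1$ and $v_2$, and $T$ is positive along $v_1$, then $T$ is positive along $v_2$.
\end{lemma}

\begin{proof}
Maps of finite free $\mc O$-modules form a Krull--Schmidt category, with duality given by the conjugate transpose. A Hermitian matrix is an object equipped with a nondegenerate Hermitian form. By \cite{QSS}, it is an orthogonal sum of hyperbolic forms and of forms on indecomposable objects. Positivity along $v_1$ excludes hyperbolic summands of $T$ and $T'$.

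Two forms on an indecomposable object differ by a self-adjoint unit of its endomorphism ring. This ring is complete and local with residue field $\C$. So the unit is plus or minus the square of a self-adjoint unit, and the two forms are isometric up to sign. Thus each orthogonal summand of $T$ is isometric, up to sign, to one of $T'$. Positivity along $v_1$ forces the sign to be $+$.
\end{proof}

\subsection{Quasisplit groups}

\begin{theorem}\label{t:qs}
In case (1) of Theorem \ref{t:main}, if $\nu$ is real and $\ol X(\nu)$ is unitary, then so is $\ol X^\R(\delta,\nu)$.
\end{theorem}

\begin{proof}
Embed $G$ in a group with the same derived group whose center is an induced torus, and extend $\delta$. The roots of $Z$ do not change, and the Langlands quotient of the larger group restricts to $\ol X^\R(\delta,\nu)$. So we may work in the setting of Section \ref{s:gram}. A factor $E_8$ of $Z$ comes from a direct factor of $G_\R$, split or complex of type $E_8$, and we treat such factors separately. Write $\nu=h/2+\eta$ with $\eta$ on no wall. Theorem \ref{t:class} leaves two cases.

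\emph{Suppose that $\eta$ is accessible.} Use the notation of Definition \ref{d:acc}. Let $L_j\supset L_0$ be the real Levi subgroup dual to the centralizer of $\bigcap_{i\le j}\ker\gamma_i\subset\mf c$. Write $A_j$ for the operators of Section \ref{s:ops} for $L_j$, with the parabolic subgroups chosen compatibly. Put $w_j=s_{\gamma_1}\cdots s_{\gamma_j}$. We show by induction that $A_j(w_j,\eta_j)$ is positive definite. For $j=0$ it is the identity on $\pi$.

Every point of $[\eta_{j-1},\eta_j]$ is accessible for $L_j$ and lies on no wall of $L_j$. By Proposition \ref{p:bound}(1) it satisfies \eqref{e:two} for $L_j$. So $A_j(w_j,\cdot)$ is regular and invertible on this segment, by Proposition \ref{p:ops}(1). It is Hermitian there because $w_j$ acts on the segment by $-1$.

At the initial point we have $\gamma_j(\eta_{j-1})=0$. So Proposition \ref{p:ops}(2) gives
\[
A_j(w_j,\eta_{j-1})=A_j(w_{j-1},\eta_{j-1}).
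\]
The right side is induced from $A_{j-1}(w_{j-1},\eta_{j-1})$, which is positive. By continuity on each $K$-type, $A_j(w_j,\eta_j)$ is positive.

Taking $j=r$, the representation of $L_r$ induced from $\pi\otimes e^\eta$ is unitary. Induce it unitarily to $G_\R$. The constituent containing $\mu$ is $\ol X^\R(\delta,\nu)$.

\emph{Suppose that $\eta$ lies in the region \eqref{e:region}.} The cube $0<a_i<\frac12$ consists of accessible parameters, and it is unitary for $\HH(Z)$. The point $\eta^\circ=(\frac12,\frac12,\frac12,\frac12)$ lies in the closure of the cube. It also lies in the closure of \eqref{e:region}, which is entered from $\eta^\circ$ in the direction $(-5,-3,2,4)$.

Fix $\tau$. Let $T$ be the matrix of $A(-1,\cdot)$ on the multiplicity space of $\tau$, and let $T'$ be the corresponding operator on the induced $\HH(Z)$-module. Multiply both by the square of one real polynomial, so that they are regular at $\eta^\circ$. As maps of lattices they are the same multiple of the transitions from $I_\p$ to $I_{-\p}$. By Proposition \ref{p:bound} and Corollary \ref{c:wall}, the completion of $T$ at $\eta^\circ$ is a summand of a sum of copies of that of $T'$.

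Choose generic directions $v_1$ into the cube and $v_2$ into \eqref{e:region}. Then $T'$ is positive along both. The operator $A(-1,\cdot)$ is positive on the cube by the first case, so $T$ is positive along $v_1$. By Lemma \ref{l:KS}, it is positive along $v_2$. Finally, $A(-1,\cdot)$ is regular and invertible on the convex region \eqref{e:region}, by Propositions \ref{p:bound} and \ref{p:ops}(1). So it is positive throughout that region.
\end{proof}

\subsection{Generalized Verma modules}
The argument of Lemma \ref{l:supp} also gives an irreducibility criterion for highest weight modules. Let $\mf l+\mf n$ be a parabolic subalgebra of $\g$ containing a fixed Borel subalgebra. Let $\mf l^\vee+\mf n^\vee$ be the dual parabolic subalgebra. Let $\zeta\in\mf h^*$ be real and dominant for $\mf l$, and let $Y(\zeta)$ be the simple $\mf l$-module with highest weight $\zeta-\rho$.

\begin{lemma}\label{l:verma}
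Suppose that $e\in\mf l^\vee$ satisfies $[\zeta,e]=e$, and that all eigenvalues of $\zeta$ on $\mf n^\vee/[e,\mf n^\vee]$ are less than $1$. Then $U(\g)\otimes_{U(\mf l+\mf n)}Y(\zeta)$ is irreducible.
\end{lemma}

\begin{proof}
Define $\mc G$ (taken connected), $\mc P$ and $\mc N$ with $\zeta$ in place of $s$. Let $\mc B$ be the intersection of $\mc G$ with the dual Borel subgroup. By the Kazhdan--Lusztig theorem, the simple modules in the block correspond to the intersection complexes $F$ of the $\mc B$-orbits on $\mc G/\mc P$. The multiplicity in the Verma module of $w\zeta$ is the total dimension of the stalk at $w\cdot o$, where $o$ is the base point.

Restrict $F$ to the flag variety of $\mf l^\vee\cap\operatorname{Lie}\mc G$ through $o$. This is a hyperbolic restriction, so it is semisimple. Inverting the multiplicity matrix for $\mf l$, we see that the multiplicity in our generalized Verma module is the number of its summands of the form $\C_o[k]$. We must show that there are none unless $F$ belongs to the orbit of $o$, in which case there is just one.

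Restrict $F$ to the slice $\Sigma=\mc N\cap\mc B^-$, and shift it to be perverse. Put $f(n)=\langle e,\log n\rangle$. As in Lemma \ref{l:supp}, $\Phi F$ is supported where $\Ad(n)e$ lies in the nilradical of $\operatorname{Lie}\mc B$. Write $n=n_0n'$, with $n_0$ in the Levi factor and $n'$ in the radical opposite to $\mf n^\vee$. The condition forces $\Ad(n')e=e$. The hypothesis says that $\operatorname{ad}e$ is injective on the part of this opposite radical which lies in $\operatorname{Lie}\mc N$. So $n'=1$.

Thus $\Phi F$ is supported on the Levi part $\iota:\Sigma_0\to\Sigma$. A central cocharacter of the Levi factor fixes $f$ and contracts $\Sigma$ to $\Sigma_0$. So $\Phi\iota^*F=\iota^*\Phi F$ by \cite{R}, and this is perverse. Any summand $\C_o[k]$ of $\iota^*F$ therefore has $k=0$. It gives a nonzero map $F\to\C_o$ of simple perverse sheaves on $\Sigma$, so $F=\C_o$ on the slice.
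\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:final}
Write $\varphi(z)=(z/\bar z)^\lambda$, so that $\lambda$ acts on $\g^\vee(k)$ by $k/2$. Let $\mf q=\g'+\mf u$ be the $\theta$-stable parabolic subalgebra defined by $\lambda$. By \cite[Chapter 6]{V1} and \cite[Chapter XI]{KV}, the group $G'_\R$ is quasisplit, and $X^\R(\xi,\nu)$ is cohomologically induced from a principal series of $G'_\R$ of the kind in case (1). Its lowest $K$-types come from those of that principal series through the bottom layer.

Up to a central twist, the parameter for $G'_\R$ is $\varphi$, so the group $Z$ is the same. By Theorem \ref{t:qs}, each Langlands subquotient $Y$ of this principal series is unitary. It suffices to show that cohomological induction takes $Y$ to a unitary module.

We use Vogan's criterion \cite[Theorem 7.1]{V2}. Let $Y_t$ be the central twist of $Y$ for which $U(\g)\otimes_{U(\bar{\mf q})}Y_t$ has infinitesimal character $\zeta_t=(1+t)\lambda+\nu$. If $Y$ is unitary and the Shapovalov form on this module is nondegenerate for all $t\ge0$, then the cohomologically induced module is unitary.

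Write $\nu=h/2+\eta$, and form $L_0\subset G'$ and $\pi$ as in Section \ref{s:lat}. Choose a parabolic subalgebra $\mf l_0+\mf n_0$ of $\g'$ such that $\eta\le0$ on $\mf n_0^\vee$. The eigenvalues of $\zeta_t$ on $\mf n_0^\vee/[e,\mf n_0^\vee]$ are then at most $0$. The element $\varphi(j)$ identifies the $Z$-modules $\g^\vee(k)$ and $\g^\vee(-k)$. So by \eqref{e:hyp}, the eigenvalues of $\zeta_t$ on $\g^\vee(-k)/[e,\g^\vee(-k)]$ are at most
\[
d(\g^\vee(k))-(1+t)k/2<1 .
\]
Lemma \ref{l:verma} therefore applies to $\mf l_0+(\mf n_0+\bar{\mf u})$. It shows that
\[
Y'_t=U(\g')\otimes_{U(\mf l_0+\mf n_0)}Y(\zeta_t)\qquad\text{and}\qquad U(\g)\otimes_{U(\bar{\mf q})}Y'_t
\]
are irreducible.

Next, the annihilator of $Y'_t$ kills $Y_t$. Indeed, $Y$ is a subquotient of the representation induced from $\pi\otimes e^\eta$ using the parabolic subgroup opposite to $\mf n_0$. Taylor expansion embeds that representation in a produced module, whose annihilator depends only on that of $\pi$. After the central twist, $\pi$ and $Y(\zeta_t)$ have the same maximal annihilator. Replacing one by the other, the $\mf h$-finite part of the produced module has the character of $Y'_t$, and hence is $Y'_t$.

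In each degree the Shapovalov map is given by a $\g'$-invariant matrix $S$ with entries in $U(\g')$. It acts invertibly for $Y'_t$, on a module of finite length. So $p(S)$ acts there by zero for some polynomial with $p(0)\ne0$. The entries of $p(S)$ then kill $Y_t$, and $S$ acts invertibly for $Y_t$. Vogan's criterion now gives the first assertion of the theorem.

It remains to verify \eqref{e:hyp} in the three listed cases. In case (1), $\g^\vee(k)=0$ for $k\neq0$. In case (2), $Z$ is a Levi subgroup of the dual of the underlying complex group, and a factor $E_8$ of $Z$ acts trivially on $\g^\vee(k)$ for $k\ne0$. So Proposition \ref{p:bound}(2) applies.

In case (3), decompose the defining module of $G^\vee$ as $\bigoplus_p V(p)$, where $\varphi(z)$ acts on $V(p)$ by $(z/|z|)^p$. On each $V(p)$, the group $Z$ acts through defining modules of classical groups and their duals. Because $\varphi(j)^2=\varphi(-1)$, orthogonal groups occur for only one parity of $p$. By Lemma \ref{l:cube}, the eigenvalues of $\eta$ on $V(p)$ are less than $1$ in absolute value for that parity, and less than $\frac12$ for the other. Since $\g^\vee(k)\subset\bigoplus_pV(p)^*\otimes V(p+k)$, we get $d(\g^\vee(1))<\frac32$, and $d(\g^\vee(k))<2$ for all $k$. \qed

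\begin{example}\label{ex:F4}
Let $G_\R$ be split of type $F_4$. Grade $\g^\vee$ by the long simple root adjacent to the double bond. Then $\g^\vee(0)$ has type $A_1+A_2$, and $\g^\vee(1)=\C^2\otimes S^2\C^3$. Take for $\varphi(j)$ the Tits lift of the product of the long elements of $G^\vee$ and of this Levi subgroup. Its square acts on $\g^\vee(k)$ by $(-1)^k$, so we obtain a parameter $\varphi$, with $\z=\mf{sl}(2)\oplus\mf{so}(3)$.

Write the positive roots of $Z$ as $2a$ and $b$. Then $\ol X(\nu)$ is unitary on the rectangle $|a|\le\frac12$, $|b|\le1$. In its dominant interior $d(\g^\vee(1))=a+2b$, and the line $a+2b=\frac32$ crosses that interior.

At a generic point of this line the infinitesimal character is regular. A complex coroot takes the value $2$ on it, and the $\theta$-conjugate coroot takes the value $-1$. So $X^\R(\xi,\nu)$ is reducible \cite{SV}, and the first Jantzen layer below the Langlands quotient is nonzero \cite{BB}. The invariant form changes sign on this layer as the line is crossed, while it keeps its sign on the Langlands quotient. It cannot be definite on both sides. Hence \eqref{e:hyp} cannot be removed from Theorem \ref{t:main}.
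\end{example}

\end{document}
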